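\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{innercustomtheorem}{Theorem}
\newenvironment{customtheorem}[1]
  {\renewcommand\theinnercustomtheorem{#1}\innercustomtheorem}
  {\endinnercustomtheorem}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\bN}{\mathbb{N}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
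\newcommand{\cW}{\mathcal{W}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}

\title[Uncomputability in a single Bell scenario]{Uncomputability of Quantum Correlations in a Single Bell Scenario}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By $\mathrm{MIP}^*=\mathrm{RE}$, no algorithm approximates the quantum correlation sets $C_{qa}(n,k)$ when $n$ and $k$ are part of the input. This leaves open whether each of these convex bodies, taken by itself, can be approximated by some algorithm. We show that the answer is no, already with two measurements per party. More precisely, there is one Bell scenario in which every synchronous game is encoded by a single correlation, in the models $q$, $qs$, $qa$ and $qc$ at once. In this scenario, membership is $\mathrm{RE}$-complete for $C_q$ and $\Pi_2$-complete for $C_{qa}$, which goes beyond a theorem of Fu, Miller and Slofstra \cite{FMS25}. The proof adapts the rigid matrix construction that Scherer \cite{Sch26} and Harris \cite{Ha26} used for the Smith-Ward problem. As an application, we prove that convertibility of coherent quantum states under thermal operations is undecidable, even approximately, for a fixed finite system in a fixed initial state.
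\end{abstract}

\maketitle

\section{Introduction}

The problem of describing the correlations that quantum mechanics allows in a given Bell experiment goes back to Tsirelson \cite{Ts93}. In the \textbf{scenario} $(n,k)$, each of two parties chooses one of $n$ measurements with $k$ outcomes. A \textbf{correlation} is a family $p(a,b|x,y)$ of probability distributions on pairs of outcomes, one for each pair of measurements. Let $\cC(n,k)=C^*(\bZ_k^{*n})$ be the universal $C^*$-algebra of $n$ projection-valued measures (PVMs) $(P_{x,a})_a$ with $k$ outcomes. A state $\varphi$ on $\cC(n,k)\otimes_{\max}\cC(n,k)$ has the correlation
\[ p(a,b|x,y)=\varphi(P_{x,a}\otimes P_{y,b}). \]
These correlations form the set $C_{qc}(n,k)$. Vector states of tensor product representations give $C_{qs}(n,k)$, and the finite-dimensional ones give $C_q(n,k)$. The closure of $C_q(n,k)$ is denoted by $C_{qa}(n,k)$, and it corresponds to the states on the minimal tensor product. None of the four sets changes if positive operator-valued measures (POVMs) are allowed in place of PVMs \cite{Fr12,JNPPSW11}.

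In practice one fixes the scenario and maximizes a linear functional, called a \textbf{Bell functional}, over $C_{qa}(n,k)$. We say that $C_{qa}(n,k)$ is \textbf{computable} if some algorithm, given a rational Bell functional and a rational $\varepsilon>0$, returns this maximum to within $\varepsilon$. The question addressed in this paper is whether $C_{qa}(n,k)$ is computable for each fixed $n$ and $k$.

A great deal is known when the scenario is allowed to grow. Slofstra proved that the existence of perfect strategies for non-local games is undecidable \cite{Sl19,Sl20}. Ji, Natarajan, Vidick, Wright and Yuen proved that the quantum value cannot even be approximated \cite{JNVWY20}, and Mousavi, Nezhadi and Yuen showed that deciding whether it equals $1$ is $\Pi_2$-complete \cite{MNY22}. Natarajan and Zhang made the number of questions constant, with an unbounded number of answers \cite{NZ23}. These results rule out one algorithm for all scenarios. They do not rule out a separate algorithm for each.

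For a fixed scenario, the strongest result that we know of is due to Fu, Miller and Slofstra \cite{FMS25}. They proved that exact membership in $C_{qa}(n,k)$ and in $C_{qc}(n,k)$ is $\mathrm{coRE}$-hard for suitable constants $n$ and $k$. This does not obstruct approximation: the set $C_{qa}(n,k)$ could be computable and still have a $\mathrm{coRE}$-hard membership problem. Their theorem also does not cover $C_q$ or $C_{qs}$. As far as we know, both points have remained open. We settle them by showing that one scenario already contains every synchronous game.

\begin{customtheorem}{\ref{theorem: universal scenario}}
(abridged) There is an $n_0\in\bN$ such that the following holds for $(n,k)=(n_0,2)$ and for $(n,k)=(2,2n_0)$. From any synchronous game $\cG$, of any size, one can compute a correlation $p_{\cG}$ in the scenario $(n,k)$, with algebraic entries, such that for each $t\in\{q,qs,qa,qc\}$,
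\[ p_{\cG}\in C_t(n,k)\iff \cG\text{ has a perfect $t$-strategy}. \]
\end{customtheorem}

Two measurements, like two outcomes, is the least number for which non-classical correlations exist. The encoding is robust enough to carry the gap in $\mathrm{MIP}^*=\mathrm{RE}$, and this gives our main result.

\begin{customtheorem}{\ref{theorem: not computable}}
Let $(n,k)$ be $(n_0,2)$ or $(2,2n_0)$. From a Turing machine $\sM$ one can compute a rational Bell functional $L_{\sM}$ in the scenario $(n,k)$ whose maximum over $C_{qa}(n,k)$ is greater than $\frac34$ if $\sM$ halts, and at most $\frac12$ otherwise. In particular, $C_{qa}(n,k)$ is not computable.
\end{customtheorem}

The coefficients of $L_{\sM}$ are necessarily unbounded, since a finite table of values handles all bounded functionals to a fixed precision. In the same two scenarios, we show that membership is $\mathrm{RE}$-complete for $C_q$, $\mathrm{RE}$-hard for $C_{qs}$ and $\Pi_2$-complete for $C_{qa}$ (Corollary \ref{corollary: membership}). We also show that the volume of $C_{qa}(n,k)$ is an uncomputable real number (Corollary \ref{corollary: volume}).

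The method comes from recent work on the Smith-Ward problem. Generalizing an example of Scherer \cite{Sch26}, Harris \cite{Ha26} places the generators of a $C^*$-algebra $\cA$ in the entries of one matrix over $\cA$, and pairs this matrix with $D=\diag(1,2,\dots,N)$. More generators then require larger matrices, but not more of them. The pair is rigid because the extreme eigenspaces of $D$ cannot move, and this spreads along partial isometries to the other eigenspaces. We use the same exchange of number for size, and the same propagation from the end of the spectrum. One further step is needed. In \cite{Ha26} the algebra $M_N(\cA)$ is given, and what is constrained is a completely positive map on it. A Bell experiment provides no such algebra, so the matrix units and the relations of $\cA$ must themselves be enforced by a bounded number of equations. We store the relations in the digits of a few coefficients and read them off from the bottom eigenspace of $D$ upwards. Storing an input in the digits of a parameter is a familiar device \cite{SS95,CPW15}, and correlations of constant size that certify matrix algebras of unbounded size appear in \cite{MPS24}.

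Lastly, we apply these results to quantum thermodynamics. A central problem there is to decide when one state of a finite system can be converted into another by a thermal operation \cite{JWZGB00,HO13}; see the survey \cite{Lo19}. The answer is known for states that commute with the Hamiltonian \cite{HO13} and for qubits \cite{CSHO15}. For a larger class of operations the problem is a semidefinite program \cite{GJBDM18}, but that class permits strictly more conversions \cite{DDH21}. We show that for thermal operations themselves no effective criterion exists. Here $\Th(\rho)$ denotes the closure of the set of states that can be reached from $\rho$.

\begin{customtheorem}{\ref{theorem: thermal}}
Let $d\geq 2n_0+1$, let $H=\diag(\epsilon_1,\dots,\epsilon_d)$ have distinct eigenvalues, and fix an inverse temperature $\beta\geq0$. Let $\rho\in M_d$ be a state whose entries are computable and non-zero, and for which the numbers $\rho_{jj}e^{\beta\epsilon_j}$ are distinct. Then:
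\begin{itemize}
\item No algorithm, given a rational state $\sigma$ and a rational $\varepsilon>0$, computes $\dist(\sigma,\Th(\rho))$ to within $\varepsilon$.
\item There is no computable sequence $(f_j)$ of real functions on states such that $\sigma\in\Th(\rho)$ if and only if $f_j(\sigma)\leq f_j(\rho)$ for all $j$.
\end{itemize}
\end{customtheorem}

For instance, one can take $H=\diag(1,\dots,d)$, any $\beta>0$, and the uniform superposition of the energy levels.

Section \ref{section: rigid} constructs a system of equations of fixed size whose solutions are matrices over the solutions of an arbitrary constraint system. In Section \ref{section: forcing} we turn this system into a correlation and prove Theorem \ref{theorem: universal scenario}. Section \ref{section: uncomputable} contains Theorem \ref{theorem: not computable} and the two corollaries, and Section \ref{section: thermal} treats thermal operations.

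\section{A rigid system of equations of fixed size}\label{section: rigid}

By a \textbf{table} we mean an array with $m\geq1$ rows and three columns, in which each cell is empty or holds a variable, and no variable occurs in two different columns. A \textbf{solution} of the table in a unital $C^*$-algebra assigns a projection to each variable so that every row sums to $1$. In this section we describe the solutions of any table by a single list of equations, in which only eight rational coefficients depend on the table.

Fix a table, and put $N=2^m$ and $h=1/N$. For $c=1,2,3$, let $\cO_c$ be the set of pairs $(i,l)$ with $i>l$ such that rows $i$ and $l$ hold the same variable in column $c$. We place row $i$ at the index $2^i$, and define elements of $M_N$ by
\[ D^\circ=h\sum_{j=1}^N je_{j,j},\qquad S^\circ=\sum_{j=1}^{N-1}e_{j+1,j},\qquad V^\circ=h\sum_{j=1}^N e_{j,1}, \]
\[ G_c^\circ=h\sum_{(i,l)\in\cO_c}e_{2^i,2^l},\qquad T_c^\circ=h\sum_{(i,l)\in\cO_c}(S^\circ)^{2^i-2^l}. \]
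Let $Z_0^\circ$, $Z_c^\circ$ and $Z_{3+c}^\circ$ be the diagonal projections whose supports are, respectively,
\[ \{2^i:1\leq i\leq m\},\qquad \{2^i:\text{cell $(i,c)$ is not empty}\},\qquad \{2^i-2^l+1:(i,l)\in\cO_c\}. \]
The differences $2^i-2^l$ with $i>l$ are distinct, so $G_c^\circ=Z_0^\circ T_c^\circ Z_0^\circ$. In this way the graph $G_c^\circ$ is cut out of a Toeplitz matrix, which is described by a single binary word. Finally, for $0\leq r\leq 6$, write $Z_r^\circ=\diag(z_1,\dots,z_N)$ and set
\[ x_j=3\sum_{i=j}^N z_i4^{j-i-1},\qquad X_r^\circ=\diag(x_1,\dots,x_N),\qquad \lambda_r=x_1. \]
With $x_{N+1}=0$, we have $0\leq x_j\leq1$ and $4x_j=3z_j+x_{j+1}$. We call all of these the \textbf{standard matrices}. Each of them is a contraction.

Now let $D,S,V,X_r,Z_r,T_c,G_c$ be unknown contractions and let $E_1,E_2,E_3$ be unknown projections on a Hilbert space $\cH$. Abbreviate $\Pi=1-SS^*$. For $0\leq r\leq6$ and $1\leq c\leq3$, consider the equations
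\begin{gather}
D=D^*,\quad SS^*S=S,\quad DS-SD=hS,\quad D\Pi=h\Pi,\quad (1-D)(1-S^*S)=0, \label{equation: ladder}\\
Z_r=Z_r^*Z_r,\quad [Z_r,D]=[X_r,D]=0,\quad X_r\Pi=\lambda_r\Pi,\quad 4X_r=3Z_r+S^*X_rS, \label{equation: digits}\\
(1-S)V=h\Pi,\quad [T_c,S]=0,\quad T_c\Pi=Z_{3+c}V,\quad G_c=Z_0T_cZ_0, \label{equation: graph}\\
[E_c,D]=[E_c,G_c]=0,\quad E_cZ_c=E_c,\quad E_1+E_2+E_3=Z_0. \label{equation: table}
\end{gather}
The table enters only through $h,\lambda_0,\dots,\lambda_6$. The standard matrices satisfy (\ref{equation: ladder})--(\ref{equation: graph}), and the next two lemmas show that they are the only solution up to multiplicity.

\begin{lemma}\label{lemma: ladder}
If contractions $D,S$ satisfy (\ref{equation: ladder}), then $\cH$ can be identified with $\bC^N\otimes\cK$, for some Hilbert space $\cK$, in such a way that $D=D^\circ\otimes1$ and $S=S^\circ\otimes1$.
\end{lemma}

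\begin{proof}
For a Borel set $\Delta\subseteq\bR$, let $\cH(\Delta)$ be the corresponding spectral subspace of $D$. Since $DS=S(D+h)$, we have $S\cH(\Delta)\subseteq\cH(\Delta+h)$ and $S^*\cH(\Delta)\subseteq\cH(\Delta-h)$. As $D$ is bounded, $S$ is nilpotent. Moreover, $S$ is a partial isometry with $\ker S^*\subseteq\cH(\{h\})$ and $\ker S\subseteq\cH(\{1\})$.

The subspace $\cH(\bR\setminus\{h,2h,3h,\dots\})$ is invariant under $S^*$, and $S^*$ is isometric on it. By nilpotency it is zero. Since $\|D\|\leq1$, it follows that $\cH$ is the direct sum of the spaces $\cH_j=\cH(\{jh\})$ for $1\leq j\leq N$. For $j<N$, both $S:\cH_j\to\cH_{j+1}$ and its adjoint are isometric, so this map is unitary. Also $S\cH_N=0$. We take $\cK=\cH_1$ and identify $\cH_j$ with $\cK$ through $S^{j-1}$.
\end{proof}

\begin{lemma}\label{lemma: digits}
If the contractions $D,S,V,X_r,Z_r,T_c,G_c$ satisfy (\ref{equation: ladder})--(\ref{equation: graph}), then under the identification of Lemma \ref{lemma: ladder}, each of them is the corresponding standard matrix tensored with $1$.
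\end{lemma}

\begin{proof}
Fix $r$, and let $z_j$ and $x_j$ be as above. Since $X_r$ and $Z_r$ commute with $D$, they are block diagonal. Their blocks are contractions $X(j)$ and projections $Z(j)$ on $\cK$, and with $X(N+1)=0$ we have
\[ X(1)=x_11,\qquad 4X(j)=3Z(j)+X(j+1). \]
Suppose that $X(j)=x_j1$. Subtracting $4x_j=3z_j+x_{j+1}$ gives
\[ 3\|Z(j)-z_j1\|=\|x_{j+1}1-X(j+1)\|\leq2. \]
A projection at distance less than $1$ from $z_j1\in\{0,1\}$ is equal to it. Hence $Z(j)=z_j1$, and then $X(j+1)=x_{j+1}1$. By induction, $X_r$ and $Z_r$ are standard.

Since $1-S$ is invertible, $V=h(1-S)^{-1}\Pi$ is standard. Next, $T_cS^j\Pi=S^jZ_{3+c}V$ for every $j\geq0$. The ranges of the operators $S^j\Pi$ span $\cH$, so these identities determine $T_c$. Thus $T_c$ is standard, and so is $G_c=Z_0T_cZ_0$.
\end{proof}

\begin{theorem}\label{theorem: rigid system}
Up to unitary equivalence, the solutions of (\ref{equation: ladder})--(\ref{equation: table}) are exactly the following. The space is $\bC^N\otimes\cK$, the contractions are the standard matrices tensored with $1$, and
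\begin{equation} E_c=\sum_{i=1}^m e_{2^i,2^i}\otimes f_{i,c}, \label{equation: form of E} \end{equation}
where $f_{i,c}$ is the projection in cell $(i,c)$ for some solution of the table on $\cK$ (and $f_{i,c}=0$ for an empty cell). The operators $1\otimes f_{i,c}$ belong to $C^*(S,E_1,E_2,E_3)$.
\end{theorem}

\begin{proof}
By Lemma \ref{lemma: digits}, we need only interpret (\ref{equation: table}) when the contractions are standard. The projection $E_c$ commutes with $D$ if and only if it is block diagonal. Then $E_cZ_c=E_c$ says that it has the form (\ref{equation: form of E}), with zeros at the empty cells. Commuting with $G_c$ says that $f_{i,c}=f_{l,c}$ for $(i,l)\in\cO_c$, so that $f_{i,c}$ depends only on the variable in the cell. The last equation says that each row sums to $1$. The final claim holds because $S^\circ$ generates $M_N$.
\end{proof}

\section{Correlations that force a game}\label{section: forcing}

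A \textbf{synchronous game} $\cG$ consists of finite sets of questions and answers, together with a set of losing tuples $(a,b,x,y)$ that contains every $(a,b,x,x)$ with $a\neq b$. A \textbf{perfect $t$-strategy} is a correlation in $C_t$ that vanishes on all losing tuples. A \textbf{representation} of $\cG$ in a unital $C^*$-algebra is a family of PVMs $(f_{x,a})_a$ with $f_{x,a}f_{y,b}=0$ for every losing tuple. A correlation is called synchronous if $p(a,b|x,x)=0$ whenever $a\neq b$.

Let $\cA$ be a unital $C^*$-algebra with a tracial state $\tau$. We say that $(\cA,\tau)$ has type $q$, and also type $qs$, if $\cA$ is finite-dimensional. It has type $qa$ if it has a trace-preserving embedding into an ultrapower of the hyperfinite $\mathrm{II}_1$ factor, and it always has type $qc$. Each type is preserved by finite direct sums and by passing to matrices. We use two known results.

\begin{itemize}
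\item[(A)] If $\cG$ has a perfect $t$-strategy, then it has a representation in some $(\cA,\tau)$ of type $t$. For any PVMs $(f_{x,a})_a$ in an algebra of type $t$, the correlation $\tau(f_{x,a}f_{y,b})$ belongs to $C_t$ \cite{PSSTW16,KPS18}.
\item[(B)] From $\cG$ one can compute a finite graph $\Gamma$ with the following property. A unital $C^*$-algebra contains a representation of $\cG$ if and only if it contains a $3$-coloring of $\Gamma$, that is, PVMs $(g_{v,1},g_{v,2},g_{v,3})$ indexed by the vertices, with $g_{u,j}g_{v,j}=0$ for every edge $uv$ and color $j$. This is due to Harris \cite{Ha24}, following Ji \cite{Ji13}.
\end{itemize}

We pass through colorings because their traces can be known in advance.

\begin{lemma}\label{lemma: game to table}
From $\cG$ one can compute a table, and a rational weight for each of its variables, such that:
\begin{enumerate}
\item A unital $C^*$-algebra containing a solution of the table contains a representation of $\cG$.
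\item If $\cG$ has a perfect $t$-strategy, then the table has a solution in some $(\cA,\tau)$ of type $t$ in which the trace of every variable is its weight.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma$ be as in (B). Its $3$-colorings correspond to the solutions in projections of
\[ g_{v,1}+g_{v,2}+g_{v,3}=1,\qquad g_{u,j}+g_{v,j}+g_{uv,j}=1, \]
with one extra unknown $g_{uv,j}$ for each edge and color. For each unknown $g$ and each column $c$, create variables $g^{(c)}$ and $\bar g^{(c)}$ belonging to that column, with weights $\frac13$ and $\frac23$. For each equation $g+g'+g''=1$ above, include the row $(g^{(1)},g'^{(2)},g''^{(3)})$. For each $g$ and all $c\neq c'$, include a row containing only $g^{(c)}$ and $\bar g^{(c')}$. The latter rows say exactly that the three variables $g^{(c)}$ are equal and that each $\bar g^{(c)}$ is their complement. So solutions of the table correspond to $3$-colorings, and (1) follows from (B).

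For (2), facts (A) and (B) give a $3$-coloring in an algebra of type $t$. Take the direct sum of its three cyclic recolorings, with the averaged trace. Then every $g_{v,j}$ has trace $\frac13$, and hence so does every $g_{uv,j}$.
\end{proof}

A synchronous correlation records only the traces of products of two projections. This is enough to detect linear relations among the projections, as observed in \cite{DPP19,MR20}. We therefore rewrite (\ref{equation: ladder})--(\ref{equation: table}) as a list of such relations, by a variant of the classical von Staudt construction.

For each unknown contraction $Y$, substitute $Y=\frac12(u_Y+v_Y)$ with unknown unitaries $u_Y,v_Y$. Substitute $E_c=\frac12(1-U_c)$ with an unknown unitary $U_c$, and add the equation $U_c=U_c^{-1}$. Every equation now has the form
\begin{equation} \sum_{w\in\cW}\kappa_w w=0, \label{equation: words} \end{equation}
where the $\kappa_w$ are rational and $\cW$ is a finite subset of the free group on the unknown unitaries. We take $\cW$ to consist of $1$, the generators and their inverses, and all initial segments of the reduced words that occur when $h$ and the $\lambda_r$ are treated as indeterminates. Then $\cW$ does not depend on the table. The only words in $\cW$ that involve $U_c$ are
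\begin{equation} U_c^{\pm1},\quad U_cg,\quad gU_c,\qquad\text{where } g\in\{u_Y,v_Y\}\text{ and }Y\in\{D,G_c,Z_c\}. \label{equation: words with U} \end{equation}

Given values of the unknown unitaries in an algebra $\cB$, define elements of $M_3(\cB)$ by $F_i=e_{i,i}\otimes1$ and $R_{ij}(w)=e_{i,j}\otimes w+e_{j,i}\otimes w^*$, for $i<j$ and $w\in\cW$. The following are projections:
\begin{gather}
F_i,\qquad \tfrac12\big(F_i+F_j\pm R_{ij}(w)\big),\qquad \tfrac12\big(F_i+F_j+\tfrac35(F_i-F_j)+\tfrac45R_{ij}(w)\big), \label{equation: corner projections}\\
\tfrac13\big(1+R_{12}(v)+R_{23}(w)+R_{13}(vw)\big)\qquad(v,w,vw\in\cW). \label{equation: product projections}
\end{gather}
List these expressions as $P_1,\dots,P_{n_0}$. This defines the absolute constant $n_0$, which we have not tried to minimize.

Conversely, given arbitrary projections $P_1,\dots,P_{n_0}$, let $F_i$ be the corresponding member of the list, and let $R_{ij}(w)$ be the difference of the two members with signs $\pm$. Let $\cL$ be the following list of linear relations among $1,P_1,\dots,P_{n_0}$:
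\begin{itemize}
\item $F_1+F_2+F_3=1$;
\item each $P_x$ equals its expression in (\ref{equation: corner projections}) or (\ref{equation: product projections});
\item $\sum_w\kappa_wR_{12}(w)=0$ for each of the equations (\ref{equation: words}).
\end{itemize}

\begin{lemma}\label{lemma: linear relations}
Form $\cL$ from the table of Lemma \ref{lemma: game to table}. If projections $P_1,\dots,P_{n_0}$ on a non-zero Hilbert space $\cH$ satisfy $\cL$, then the $C^*$-algebra they generate contains a representation of $\cG$.
\end{lemma}

\begin{proof}
The $F_i$ are mutually orthogonal. The two projections with difference $R_{ij}(w)$ have sum $F_i+F_j$, so $R_{ij}(w)$ is a self-adjoint unitary in the corner determined by $F_i+F_j$. So are $F_i-F_j$ and $\frac35(F_i-F_j)+\frac45R_{ij}(w)$. Squaring the last operator shows that $R_{ij}(w)$ anticommutes with $F_i-F_j$. Hence $R_{ij}(w)=u_{ij}(w)+u_{ij}(w)^*$ for a unitary $u_{ij}(w):F_j\cH\to F_i\cH$.

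Comparing the $(1,3)$ entries of (\ref{equation: product projections}) and of its square gives
\[ u_{13}(vw)=u_{12}(v)u_{23}(w). \]
Identify the three spaces $F_i\cH$ through $u_{12}(1)$ and $u_{23}(1)$. Taking $v=1$ or $w=1$ shows that $u_{12}=u_{13}=u_{23}$ as functions on $\cW$. This common function $u$ satisfies $u(vw)=u(v)u(w)$ whenever $v,w,vw\in\cW$. By the choice of $\cW$, the operator $u(w)$ is therefore the word $w$ evaluated at the values of $u$ on the generators. The last relations in $\cL$ now give (\ref{equation: words}).

An average of two unitaries is a contraction, so we have a solution of (\ref{equation: ladder})--(\ref{equation: table}). The algebra $C^*(P_1,\dots,P_{n_0})$ contains $M_3\otimes1$ and each $1\otimes u(w)$. By Theorem \ref{theorem: rigid system} it contains a solution of the table, and Lemma \ref{lemma: game to table} applies.
\end{proof}

We say that a correlation $p$ in the scenario $(n,k)$ \textbf{forces} $\cG$ if there are POVMs $(M_{x,a})_a$ and $(N_{y,b})_b$ in $\cC(n,k)$, indexed by the questions and answers of $\cG$, such that
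\[ \varphi(M_{x,a}\otimes N_{y,b})=0 \]
for every losing tuple and every state $\varphi$ with correlation $p$. It is important that the POVMs do not depend on $\varphi$. If $p\in C_t(n,k)$ forces $\cG$, then these POVMs give a perfect $t$-strategy. A correlation outside $C_{qc}(n,k)$ forces every game vacuously.

\begin{proposition}\label{proposition: two outcomes}
From $\cG$ one can compute a synchronous non-signalling correlation $p$ in the scenario $(n_0,2)$, with algebraic entries, that forces $\cG$. If $\cG$ has a perfect $t$-strategy, then $p(a,b|x,y)=\tau(P_{x,a}P_{y,b})$ for some PVMs in an algebra of type $t$.
\end{proposition}

\begin{proof}
We write $P_{x,1}=P_x$ and $P_{x,0}=1-P_x$. By polar decomposition, each standard matrix $Y^\circ$ is the average of two unitaries $u_Y,v_Y$ in the finite-dimensional algebra $C^*(1,Y^\circ)$. These can be taken with algebraic entries, and we find them by search.

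Suppose first that $\cG$ has a perfect $t$-strategy. Take the solution in Lemma \ref{lemma: game to table}(2), define $E_c\in M_N(\cA)$ by (\ref{equation: form of E}), and put $U_c=1-2E_c$. We obtain projections $P_1,\dots,P_{n_0}\in M_3(M_N(\cA))$ that satisfy $\cL$. Denote all of the normalized traces by $\tau$. We claim that the numbers $\tau(P_xP_y)$ can be computed without knowing the solution.

We have $\tau(F_iF_j)=\frac13\delta_{ij}$ and $\tau(F_lR_{ij}(w))=0$. The trace of $R_{ij}(w)R_{i'j'}(w')$ is $\frac23\operatorname{Re}\tau(ww'^*)$ if $(i,j)=(i',j')$, and is zero otherwise. So it suffices to compute $\tau(ww'^*)$ for $w,w'\in\cW$. The projection $E_c$ commutes with $D$, $G_c$ and $Z_c$, and hence with each $g$ in (\ref{equation: words with U}). Thus every word in $\cW$ evaluates to $g$ or $gU_c$ for a known scalar matrix $g\in M_N$. The $E_c$ are mutually orthogonal, so $U_cU_{c'}$ is a known linear combination of $1,E_1,E_2,E_3$. It follows that $\tau(ww'^*)$ is a known linear combination of numbers $\tau(g)$ and $\tau(gE_c)$ with $g\in M_N$ known. Finally,
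\[ \tau(gE_c)=h\sum_{i=1}^m g_{2^i,2^i}\,\tau(f_{i,c}), \]
and $\tau(f_{i,c})$ is the weight of the variable in cell $(i,c)$, or zero if the cell is empty. This proves the claim.

For an arbitrary $\cG$, these formulas still define an array $p$ of algebraic numbers. Write each relation in $\cL$ as $\ell=0$, where $\ell\in\cC(n_0,2)$ is a rational combination of $1,P_1,\dots,P_{n_0}$. The value of a state at $\ell\otimes\ell$ is a linear function of its correlation. Test whether $p$ is a synchronous non-signalling correlation on which all of these linear functions vanish. The test succeeds if $\cG$ has a perfect $t$-strategy for some $t$.

If the test fails, replace $p$ by the correlation with uniform marginals whose two outcomes differ when $\{x,y\}=\{1,2\}$ and agree otherwise. This is synchronous and non-signalling. It lies outside $C_{qc}$, because its restriction to $x\in\{1,3\}$ and $y\in\{2,3\}$ wins the CHSH game with certainty. So it forces $\cG$.

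Suppose that the test succeeds. Let $\cI\subseteq\cC(n_0,2)$ be the closed ideal generated by the elements $\ell$, and let $c\mapsto c^{\mathrm{op}}$ be the $*$-anti-automorphism fixing each $P_x$. Let $\varphi$ be a state with correlation $p$ and GNS vector $\psi$. Synchronicity gives $(P_x\otimes1)\psi=(1\otimes P_x)\psi$, and hence $(c\otimes1)\psi=(1\otimes c^{\mathrm{op}})\psi$ for all $c$. As in \cite{PSSTW16}, it follows that $\tau(c)=\varphi(c\otimes1)$ is a trace and that $\varphi(c\otimes c'^{\mathrm{op}})=\tau(cc')$. In particular $\tau(\ell^2)=\varphi(\ell\otimes\ell)=0$, so $\tau$ vanishes on $\cI$.

If $\cI$ is the whole algebra, then no such $\varphi$ exists and we are done. Otherwise, by Lemma \ref{lemma: linear relations}, the quotient by $\cI$ contains a representation of $\cG$. Lift its PVMs to POVMs $(M_{x,a})_a$ and put $N_{y,b}=M_{y,b}^{\mathrm{op}}$. For a losing tuple we have $M_{x,a}M_{y,b}\in\cI$, so $\varphi(M_{x,a}\otimes N_{y,b})=\tau(M_{x,a}M_{y,b})=0$.
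\end{proof}

Next we reduce the number of measurements to two. Each party will draw its own question by measuring a certified entangled state, in the spirit of the introspection technique of \cite{NW19}. The measurements are those of \cite{SATWAP17}, whose rigidity was proved in \cite{SSKA21}. We include a proof, since we need it in the commuting operator model.

Let $d=n_0$ and $\alpha=\frac12(1+i)$. For $|\omega|=1$, let $J_\omega=\sum_{j<d}e_{j+1,j}+\omega e_{1,d}\in M_d$. For $1\leq j\leq d$ the matrix $J_\omega^j$ is an affine function of $\omega$, and $J_\omega^d=\omega1$. Hence
\begin{equation} J_i^j=\alpha J_1^j+\bar\alpha J_{-1}^j,\qquad J_{-i}^j=\bar\alpha J_1^j+\alpha J_{-1}^j\qquad(1\leq j\leq d). \label{equation: J identities} \end{equation}

\begin{lemma}\label{lemma: two unitaries}
Let $A,A'$ be unitaries with $A^d=1$, $A'^d=-1$ and $(\alpha A+\bar\alpha A')^j=\alpha A^j+\bar\alpha A'^j$ for $1\leq j\leq d$. Then $(A,A')$ is unitarily equivalent to a multiple of $(J_1,J_{-1})$.
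\end{lemma}

\begin{proof}
Let $C=\alpha A+\bar\alpha A'$. Then $C^d=i1$, so $C^{-1}=-i(\alpha A^*-\bar\alpha A'^*)=C^*$. Since $C^*C=1+\operatorname{Im}(A^*A')$, the unitary $A^*A'$ is self-adjoint. Write it as $1-2Q$ for a projection $Q$. Then $A'=A(1-2Q)$ and $C=A(1+(i-1)Q)$.

Put $Q_l=A^{-l}QA^l$. Let $2\leq j\leq d$, and suppose that $Q_0,\dots,Q_{j-2}$ are mutually orthogonal. Then so are $Q_1,\dots,Q_{j-1}$, and for $z\in\bC$ we get
\[ (A(1+zQ))^j=A^j(1+zQ_{j-1})\cdots(1+zQ_0)=A^j\Big(1+z\sum_{l<j}Q_l+z^2Q_{j-1}Q_0\Big). \]
Insert $z=i-1$ and $z=-2$ into $C^j=\alpha A^j+\bar\alpha A'^j$. The constant and linear terms cancel, while $(i-1)^2\neq4\bar\alpha$. So $Q_{j-1}Q_0=0$. By induction, $Q_0,\dots,Q_{d-1}$ are mutually orthogonal. The identity $A'^d=-1$ now reads $\sum_lQ_l=1$. As $A$ permutes these projections cyclically and $A^d=1$, the pair $(A,Q)$ is a multiple of $(J_1,e_{d,d})$.
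\end{proof}

The eigenvalues of $J_\omega$ are the $d$-th roots $\zeta$ of $\omega$, with eigenvectors $(\zeta^{-j})_j$. We label them by $1,\dots,d$. On a maximally entangled vector in $\bC^d\otimes\bC^d$, let the first party measure $J_1$ or $J_{-1}$, according as $x=0$ or $x=1$, and let the second measure $J_i^{\mathsf T}$ or $J_{-i}^{\mathsf T}$. Call the resulting correlation $r(s,s'|x,y)$. Its entries are algebraic. They are also strictly positive, because $\sum_{j=1}^d(\zeta/\zeta')^j\neq0$ when $(\zeta/\zeta')^d\neq1$. For a correlation $p$ in the scenario $(d,2)$, define a correlation in the scenario $(2,2d)$ by
\[ \widetilde p\big((s,a),(s',b)|x,y\big)=r(s,s'|x,y)\,p(a,b|s,s'). \]

\begin{proposition}\label{proposition: two inputs}
If $p\in C_t(d,2)$, then $\widetilde p\in C_t(2,2d)$. If $p$ forces $\cG$, then so does $\widetilde p$.
\end{proposition}

\begin{proof}
For the first claim, the parties run the strategy for $r$ and use its outcomes as questions in an independent strategy for $p$.

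For the second, write $P_{x,s}=P_{x,(s,0)}+P_{x,(s,1)}$. Attaching the eigenvalues above to these PVMs gives unitaries $A,A'$ in the first tensor factor and $B,B'$ in the second, with $d$-th powers $1,-1,i,-i$. Let $\cA_0=C^*(A,A')$ and $\cB_0=C^*(B,B')$. Let $\pi_A$ and $\pi_B$ be their representations on $\bC^d$ in the strategy defining $r$.

Let $\varphi$ be a state with correlation $\widetilde p$ and GNS vector $\psi$. Put $C_j=\alpha A^j+\bar\alpha A'^j$ and $C_j'=\bar\alpha A^j+\alpha A'^j$. Since $\alpha^2+\bar\alpha^2=0$, we have $C_j^*C_j+C_j'^*C_j'=2$, and so
\[ \|C_j\psi-B^j\psi\|^2+\|C_j'\psi-B'^j\psi\|^2=4-2\operatorname{Re}\la C_j\psi,B^j\psi\ra-2\operatorname{Re}\la C_j'\psi,B'^j\psi\ra. \]
The right side depends only on $r$. By (\ref{equation: J identities}) it vanishes for $1\leq j\leq d$. Therefore
\begin{equation} C_j\psi=B^j\psi,\qquad C_j'\psi=B'^j\psi,\qquad (\alpha B^j+\bar\alpha B'^j)\psi=A'^j\psi, \label{equation: transfer} \end{equation}
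where the third identity follows from the first two. In particular, $A\psi,A'\psi$ and $B\psi,B'\psi$ have the same span. The two algebras commute and their generators have finite order, so $\cA_0\psi$ and $\cB_0\psi$ have the same closure $\cH_0$. On $\cH_0$, the vector $\psi$ is cyclic and separating for both algebras.

By (\ref{equation: transfer}) we have $C_1^j\psi=B^j\psi=C_j\psi$, so $C_1^j=C_j$ on $\cH_0$. Thus Lemma \ref{lemma: two unitaries} applies to $(A,A')$ on $\cH_0$. By the third identity, it also applies to $(\zeta B,\zeta B')$, where $\zeta^d=-i$. So $\cA_0$ and $\cB_0$ act on $\cH_0$ as commuting copies of $M_d$, through multiples of $\pi_A$ and $\pi_B$. As $\psi$ is cyclic and separating, $\dim\cH_0=d^2$. Hence $\cH_0=\bC^d\otimes\bC^d$, with the action $\pi_A\otimes\pi_B$. In particular $(P_{0,s}\otimes P_{0,s'})\cH_0$ is one-dimensional, and it is spanned by the unit vector
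\[ \xi_{s,s'}=r(s,s'|0,0)^{-1/2}(P_{0,s}\otimes P_{0,s'})\psi. \]

We now define POVMs that do not depend on $\varphi$. Let $\eta_s$ be a unit vector in the range of $\pi_A(P_{0,s})$. The column $(\eta_se_j^*)_{j=1}^d$ over $M_d$ is an isometry. Lift it through $\pi_A$ to a contractive column $(v_{s,j})_j$ over $\cA_0$. Define $(w_{s',l})_l$ over $\cB_0$ in the same way, and put
\[ K_{s,a}=\sum_jv_{s,j}^*P_{0,(s,a)}v_{s,j},\qquad K'_{s',b}=\sum_lw_{s',l}^*P_{0,(s',b)}w_{s',l}. \]
The vectors $(v_{s,j}\otimes w_{s',l})\psi$ are multiples of $\xi_{s,s'}$, and their squared norms sum to $1$. Consequently
\[ \varphi(K_{s,a}\otimes K'_{s',b})=\la(P_{0,(s,a)}\otimes P_{0,(s',b)})\xi_{s,s'},\xi_{s,s'}\ra=p(a,b|s,s'). \]
We have $K_{s,0}+K_{s,1}\leq1$. Increase $K_{s,0}$ to make this an equality, and do the same for $K'_{s',0}$. The displayed values do not change, since they already sum to $1$.

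Dilating each $K_{s,1}$ to a projection in $M_2(\cC(2,2d))$ and compressing, we obtain a unital completely positive map $\Phi:\cC(d,2)\to\cC(2,2d)$ with $\Phi(P_{s,a})=K_{s,a}$. Define $\Phi'$ similarly. Whenever $\varphi$ has correlation $\widetilde p$, the state $\varphi\circ(\Phi\otimes\Phi')$ has correlation $p$. So if $M_{x,a}$ and $N_{y,b}$ show that $p$ forces $\cG$, then $\Phi(M_{x,a})$ and $\Phi'(N_{y,b})$ show that $\widetilde p$ does.
\end{proof}

\begin{theorem}\label{theorem: universal scenario}
Let $(n,k)$ be $(n_0,2)$ or $(2,2n_0)$. From any synchronous game $\cG$ one can compute a correlation $p_{\cG}$ in the scenario $(n,k)$, with algebraic entries, that forces $\cG$. For each $t\in\{q,qs,qa,qc\}$, we have $p_{\cG}\in C_t(n,k)$ if and only if $\cG$ has a perfect $t$-strategy.
\end{theorem}

\begin{proof}
Let $p$ be as in Proposition \ref{proposition: two outcomes}, and take $p_{\cG}=p$ or $p_{\cG}=\widetilde p$. By Proposition \ref{proposition: two inputs}, it forces $\cG$ in both cases, which gives one implication. The other follows from (A) and the same two propositions.
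\end{proof}

\section{An uncomputable correlation set}\label{section: uncomputable}

In this section $(n,k)$ is either of the scenarios in Theorem \ref{theorem: universal scenario}. Given a probability distribution $\mu$ on the pairs of questions of $\cG$, let $\val(\cG,\mu)$ be the supremum of the winning probability over $C_q$. We need two more known results.

\begin{itemize}
\item[(C)] From a Turing machine $\sM$ one can compute a synchronous game $\cG_{\sM}$ and a rational distribution $\mu_{\sM}$ with the following properties. If $\sM$ halts, then $\cG_{\sM}$ has a perfect $q$-strategy. Otherwise $\val(\cG_{\sM},\mu_{\sM})\leq\frac12$ \cite{JNVWY20}.
\item[(D)] For a finitely presented group, one can compute a sequence of upper bounds converging to the norm of a given group ring element in the full group $C^*$-algebra \cite{FNT14}.
\end{itemize}

For self-adjoint elements, write $c<c'$ if $c'-c$ is positive and invertible. If $K>\|c\|$, then $0<c$ is equivalent to $\|K1-c\|<K$. So by (D), a strict inequality between rational polynomials in the generators of $\cC(n,k)\otimes_{\max}\cC(n,k)$ can be confirmed in finite time whenever it is true. This turns the exact statement of Theorem \ref{theorem: universal scenario} into a quantitative one.

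\begin{lemma}\label{lemma: search}
There is an algorithm that, given $\cG$, a rational distribution $\mu$ and an algebraic correlation $p$ that forces $\cG$, returns a rational Bell functional $L$ such that $L(p)>\frac34$ and $L\leq\val(\cG,\mu)$ on $C_{qa}(n,k)$.
\end{lemma}

\begin{proof}
For a Bell functional $L$, let $\widehat L$ be the corresponding linear combination of the operators $P_{x,a}\otimes P_{y,b}$. For elements $f_{x,a},g_{y,b}\in\cC(n,k)$ indexed by the questions and answers of $\cG$, put
\[ W(f,g)=\sum_{(a,b,x,y)\text{ not losing}}\mu(x,y)\,f_{x,a}^*f_{x,a}\otimes g_{y,b}^*g_{y,b}. \]
The algorithm runs through all rational $L$ and all families $f,g$ of polynomials with coefficients in $\mathbb Q(i)$. It tests them in parallel until it confirms that
\begin{equation} \sum_af_{x,a}^*f_{x,a}<1,\qquad \sum_bg_{y,b}^*g_{y,b}<1,\qquad \widehat L<W(f,g),\qquad L(p)>\tfrac34, \label{equation: certificate} \end{equation}
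where the first two conditions are required for all $x$ and $y$.

Suppose that it stops. The families $f_{x,a}^*f_{x,a}$ and $g_{y,b}^*g_{y,b}$ can be increased to POVMs. So for every vector state $\varphi$ of a finite-dimensional tensor product representation, we have $\varphi(\widehat L)\leq\varphi(W(f,g))\leq\val(\cG,\mu)$. The bound passes to the closure $C_{qa}(n,k)$.

To see that it stops, take POVMs $M_{x,a},N_{y,b}$ showing that $p$ forces $\cG$, and let $W_0=W(M^{1/2},N^{1/2})$. For an array $p'$, let $F(p')$ be the minimum of $\varphi(W_0)$ over all states with correlation $p'$, and let $F(p')=+\infty$ if there is no such state. The state space is convex and weak$^*$ compact, so $F$ is convex and lower semicontinuous. Hence $F$ is the supremum of its affine minorants. Since $F(p)\geq1$, there is an affine $L_0\leq F$ with $L_0(p)>\frac78$. Constants are linear functions on correlations, so we may take $L_0$ to be a Bell functional, and then $\widehat L_0\leq W_0$.

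Choose a rational $L$ close to $L_0-\frac1{16}$. For a small $\delta>0$, choose polynomials $f_{x,a}$ and $g_{y,b}$ close to $(1-\delta)M_{x,a}^{1/2}$ and $(1-\delta)N_{y,b}^{1/2}$. These satisfy (\ref{equation: certificate}).
\end{proof}

\begin{theorem}\label{theorem: not computable}
From a Turing machine $\sM$ one can compute a rational Bell functional $L_{\sM}$ in the scenario $(n,k)$ whose maximum over $C_{qa}(n,k)$ is greater than $\frac34$ if $\sM$ halts, and at most $\frac12$ otherwise. In particular, $C_{qa}(n,k)$ is not computable.
\end{theorem}

\begin{proof}
Let $p_{\sM}$ be the correlation that Theorem \ref{theorem: universal scenario} assigns to $\cG_{\sM}$, and apply Lemma \ref{lemma: search} to obtain $L_{\sM}$. If $\sM$ halts, then $p_{\sM}\in C_q(n,k)$ and $L_{\sM}(p_{\sM})>\frac34$. Otherwise $L_{\sM}\leq\frac12$ on $C_{qa}(n,k)$ by (C).
\end{proof}

From now on, distances between arrays or matrices are taken in the entrywise maximum norm. The proof shows that
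\begin{equation} \dist(p_{\sM},C_{qa}(n,k))\geq\frac1{4\|L_{\sM}\|_1}\qquad\text{if $\sM$ does not halt}, \label{equation: gap} \end{equation}
where $\|\cdot\|_1$ is the sum of the absolute values of the coefficients. So approximate membership is undecidable as well. Moreover, no computable function of $\varepsilon$ bounds the Hilbert space dimension needed to approximate every point of $C_{qa}(n,k)$ to within $\varepsilon$. For exact membership we have the following.

\begin{corollary}\label{corollary: membership}
For correlations with algebraic entries, membership in $C_t(n,k)$ is $\mathrm{RE}$-complete for $t=q$, $\mathrm{RE}$-hard for $t=qs$, $\Pi_2$-complete for $t=qa$, and $\mathrm{coRE}$-complete for $t=qc$. In particular, $C_q(2,2n_0)\neq C_{qa}(2,2n_0)\neq C_{qc}(2,2n_0)$.
\end{corollary}

\begin{proof}
For synchronous games, the existence of a perfect $t$-strategy is $\mathrm{RE}$-hard for $t=q,qs$ by (C). It is $\Pi_2$-hard for $t=qa$ \cite{MNY22}, and $\mathrm{coRE}$-hard for $t=qc$ \cite{Sl20,KPS18}. Theorem \ref{theorem: universal scenario} transfers these lower bounds. In each fixed dimension, exact and $\varepsilon$-approximate realizability are decidable by Tarski's theorem, which gives the upper bounds for $q$ and $qa$. The upper bound for $qc$ comes from \cite{NPA08}. Sets of different complexity are different.
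\end{proof}

Apart from the restriction to two measurements or two outcomes, the case $t=qc$ is due to Fu, Miller and Slofstra \cite{FMS25}. We close this section with a single uncomputable number attached to the scenario. Volumes are taken in the affine span of the non-signalling correlations.

\begin{corollary}\label{corollary: volume}
The volume of $C_{qa}(n,k)$ is not a computable real number.
\end{corollary}

\begin{proof}
Let $K_1$ be the polytope of classical correlations. It has full dimension $\nu$ in the affine span. Enumerating finite-dimensional strategies with algebraic entries, we obtain a computable sequence of polytopes $K_1\subseteq K_2\subseteq\cdots$ whose union is dense in $C_{qa}(n,k)$. Their volumes converge to that of $C_{qa}(n,k)$.

Suppose that the limit is computable. Given $\sM$, put $\theta=(1+4\|L_{\sM}\|_1)^{-1}$, and find $j$ with $\vol C_{qa}(n,k)-\vol K_j<\theta^\nu\vol K_1$. If $\sM$ halts, then $(1-\theta)p_{\sM}+\theta K_1$ is a subset of $C_{qa}(n,k)$ of volume $\theta^\nu\vol K_1$, so it meets $K_j$. On this subset $L_{\sM}>\frac12$. Hence $\sM$ halts if and only if $\max_{K_j}L_{\sM}>\frac12$. This would decide the halting problem.
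\end{proof}

\section{State conversion under thermal operations}\label{section: thermal}

Fix $d$, $H$, $\beta$ and $\rho$ as in the statement of Theorem \ref{theorem: thermal} in the introduction. A \textbf{thermal operation} sends $\rho$ to
\[ \sigma=\operatorname{Tr}_B\big(U(\rho\otimes\gamma_B)U^*\big). \]
Here $H_B$ is a self-adjoint matrix of any size, $\gamma_B=e^{-\beta H_B}/\operatorname{Tr}e^{-\beta H_B}$, and $U$ is a unitary commuting with $H\otimes1+1\otimes H_B$. The set $\Th(\rho)$ is the closure of the set of all such $\sigma$. In this section, $C$ denotes various constants that depend only on the fixed data.

Let $\cF_d$ be the set of Gram matrices $K_{ij}=\tau(w_j^*w_i)$ of $d$ unitaries in a finite-dimensional $C^*$-algebra with a tracial state \cite{DJ11}. The link between these matrices and Schur multipliers implemented with a tracial environment is due to Haagerup and Musat \cite{HM11}. The next lemma shows that a thermal operation that preserves the diagonal of $\rho$ acts on $\rho$ as such a multiplier. Once again the rigidity comes from a diagonal matrix with distinct entries. We write $\circ$ for the entrywise product.

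\begin{lemma}\label{lemma: thermal rigidity}
If $K\in\cF_d$, then $\rho\circ K\in\Th(\rho)$. Conversely, suppose that a thermal operation sends $\rho$ to $\sigma$, and that $|\sigma_{ii}-\rho_{ii}|\leq\delta\leq1$ for all $i$. Then $\dist(\sigma,\rho\circ\cF_d)\leq C\delta^{1/2}$.
\end{lemma}

\begin{proof}
Every trace on a finite-dimensional algebra is a limit of normalized traces of representations. So the first claim follows by taking $H_B=0$ and $U=\sum_ie_{i,i}\otimes w_i$.

For the converse, write $U=\sum e_{i,j}\otimes U_{ij}$ and $\omega=\operatorname{Tr}(\gamma_B\,\cdot\,)$. Then $[H_B,U_{ij}]=(\epsilon_j-\epsilon_i)U_{ij}$ and
\begin{equation} \sigma_{ij}=\sum_{k,l}\rho_{kl}\,\omega(U_{jl}^*U_{ik}). \label{equation: output} \end{equation}
The state $\omega$ vanishes on commutators with $H_B$. As the $\epsilon_j$ are distinct, this gives $\omega(U_{il}^*U_{ik})=0$ for $k\neq l$. Hence $\sigma_{ii}=\sum_jt_{ij}\rho_{jj}$, where $t_{ij}=\omega(U_{ij}^*U_{ij})$.

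Let $\gamma=\diag(\gamma_1,\dots,\gamma_d)$ be the Gibbs state of $H$. Since $U$ is unitary, $\sum_it_{ij}=1$. Since $U$ commutes with $\gamma\otimes\gamma_B$, we also have $\sum_jt_{ij}\gamma_j=\gamma_i$. With $r_i=\rho_{ii}/\gamma_i$, these identities give
\[ \frac12\sum_{i,j}t_{ij}\gamma_j(r_i-r_j)^2=\sum_ir_i(\rho_{ii}-\sigma_{ii})\leq C\delta. \]
The $r_i$ are distinct, so $t_{ij}\leq C\delta$ for $i\neq j$. By (\ref{equation: output}) and the Cauchy-Schwarz inequality,
\[ |\sigma_{ij}-\rho_{ij}\,\omega(U_{jj}^*U_{ii})|\leq C\delta^{1/2}. \]
The contractions $U_{ii}$ lie in the commutant of $H_B$, on which $\omega$ is a trace. Write $U_{ii}=w_i|U_{ii}|$ with $w_i$ a unitary in this commutant. Then
\[ \|U_{ii}-w_i\|_2^2=\omega\big((1-|U_{ii}|)^2\big)\leq1-t_{ii}\leq C\delta, \]
and the Gram matrix of the $w_i$ has the required property.
\end{proof}

To pass from unitaries to projections, we use a device of Musat and R\o rdam \cite{MR20}. A synchronous non-signalling correlation $p$ in the scenario $(n_0,2)$ is an affine function of the numbers $m_{xy}=p(1,1|x,y)$. On the span of formal symbols $1,P_1,\dots,P_{n_0}$, define a sesquilinear form by
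\[ \la1,1\ra=1,\qquad \la P_x,1\ra=\la1,P_x\ra=m_{xx},\qquad \la P_x,P_y\ra=m_{xy}. \]
Put $w_x=1+(i-1)P_x$ and $w_{n_0+x}=1-2P_x$ for $1\leq x\leq n_0$, and put $w_j=1$ for $2n_0<j\leq d$. Let $K(p)$ be the $d\times d$ matrix $(\la w_j,w_l\ra)_{j,l}$. Its diagonal entries equal $1$. If $p$ comes from projections in a finite-dimensional tracial algebra, then $K(p)\in\cF_d$.

\begin{lemma}\label{lemma: unitaries to projections}
If $\dist(K(p),\cF_d)<\delta\leq1$, then $\dist(p,C_q(n_0,2))\leq C\delta^{1/2}$.
\end{lemma}

\begin{proof}
Choose unitaries $u_1,\dots,u_d$ in a finite-dimensional $(\cA,\tau)$ whose Gram matrix is within $\delta$ of $K(p)$. Multiplying them on the left by $u_d^*$, we may assume that $u_d=1$. The formal identity $w_{n_0+x}=(1+i)w_x-iw_d$ shows that $y_x=(1+i)u_x-i1$ satisfies $\|y_x-u_{n_0+x}\|_2\leq C\delta^{1/2}$. Hence $\|y_x^*y_x-1\|_2\leq C\delta^{1/2}$.

On the unit circle, the function $|(1+i)z-i|^2-1=2(1-\operatorname{Re}z-\operatorname{Im}z)$ vanishes only at $1$ and $i$, and both zeros are simple. By functional calculus, there is a projection $Q_x\in\cA$ with $\|u_x-1-(i-1)Q_x\|_2\leq C\delta^{1/2}$. Therefore $\tau(Q_xQ_y)$ is within $C\delta^{1/2}$ of $\frac12\tau((u_y-1)^*(u_x-1))$, and the latter is within $2\delta$ of $m_{xy}$. The result follows from (A).
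\end{proof}

\begin{theorem}\label{theorem: thermal}
Let $d\geq 2n_0+1$, let $H=\diag(\epsilon_1,\dots,\epsilon_d)$ have distinct eigenvalues, and fix $\beta\geq0$. Let $\rho\in M_d$ be a state whose entries are computable and non-zero, and for which the numbers $\rho_{jj}e^{\beta\epsilon_j}$ are distinct. Then:
\begin{itemize}
\item No algorithm, given a rational state $\sigma$ and a rational $\varepsilon>0$, computes $\dist(\sigma,\Th(\rho))$ to within $\varepsilon$.
\item There is no computable sequence $(f_j)$ of real functions on states such that $\sigma\in\Th(\rho)$ if and only if $f_j(\sigma)\leq f_j(\rho)$ for all $j$.
\end{itemize}
\end{theorem}

\begin{proof}
Given a Turing machine $\sM$, take $p_{\sM}$ and $L_{\sM}$ in the scenario $(n_0,2)$, and put $\sigma_{\sM}=\rho\circ K(p_{\sM})$. If $\sM$ halts, then $K(p_{\sM})\in\cF_d$ by Proposition \ref{proposition: two outcomes}, and so $\sigma_{\sM}\in\Th(\rho)$. We can decide whether the algebraic matrix $K(p_{\sM})$ is positive semidefinite. If it is not, then $\sM$ does not halt. So we may assume that it is, in which case $\sigma_{\sM}$ is a computable state.

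Suppose that $\dist(\sigma_{\sM},\Th(\rho))<\delta$ for a small $\delta$. The states $\sigma_{\sM}$ and $\rho$ have the same diagonal, and no entry of $\rho$ vanishes. So Lemma \ref{lemma: thermal rigidity} gives $\dist(K(p_{\sM}),\cF_d)\leq C\delta^{1/2}$, and Lemma \ref{lemma: unitaries to projections} gives $\dist(p_{\sM},C_q(n_0,2))\leq C\delta^{1/4}$. Comparing with (\ref{equation: gap}), we find a rational constant $c>0$, independent of $\sM$, such that
\[ \dist(\sigma_{\sM},\Th(\rho))\geq c\,(1+\|L_{\sM}\|_1)^{-4}\qquad\text{if $\sM$ does not halt}. \]
An algorithm as in the first point, applied to a close rational approximation of $\sigma_{\sM}$, would therefore decide the halting problem. Given a sequence as in the second point, a search for $j$ with $f_j(\sigma_{\sM})>f_j(\rho)$ would succeed exactly when $\sM$ does not halt. The non-halting machines would then be recursively enumerable, which is false.
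\end{proof}

Our results concern the whole body $C_{qa}(n,k)$, and the functionals $L_{\sM}$ vary with the machine. They do not produce one Bell inequality with an uncomputable bound.

\begin{problem}
Is there a rational Bell functional whose maximum over $C_{qa}(n,k)$ is an uncomputable real number?
\end{problem}

We also do not know whether $C_{qa}(3,2)$ and $C_{qa}(2,3)$ are computable. These are the smallest scenarios in which $\cC(n,k)$ is not nuclear, and the constant $n_0$ is far too large for our construction to reach them.

\end{document}
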